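# Zeros and global splitting of holomorphic Poisson structures on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic Poisson structure on a compact Kähler manifold has a zero if and only if it pairs to zero with every holomorphic 2-form. In particular, every Poisson structure on a Fano manifold has a zero. We also prove that Weinstein's local splitting at a point of minimal rank always globalizes to the universal cover. These results settle two conjectures of Druel, Pereira, Pym and Touzet. The second follows from a Beauville–Bogomolov decomposition for arbitrary regular foliations with vanishing first Chern class. The main new tool is a Monge–Ampère argument showing that such foliations carry invariant transverse measures.

## 1. Introduction

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$. Poisson structures and subbundles are holomorphic unless stated otherwise. Chern classes have real coefficients.

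### The problem and previous results

A bihermitian (generalized Kähler) manifold $(M,g,J_+,J_-)$ carries Hitchin's holomorphic Poisson structure, the $(2,0)$-part of $[J_+,J_-]g^{-1}$ [Hi]. Gindi [Gi] bounds from below the dimensions of the strata of its degeneracy loci, provided they are nonempty, and asks which strata exist. The underlying question is how far the rank of a Poisson structure must drop, and what the manifold looks like when the rank does not drop to zero.

For Fano manifolds, Bondal conjectured that the locus of rank at most $2k$ has a component of dimension at least $2k+1$ whenever $2k<n$. This is known for $n\le5$ [Po, GP, DPPT3]. In general, even the existence of one zero was open. Druel, Pereira, Pym and Touzet made two conjectures about a Poisson structure of minimal rank $2k$ on $X$ [DPPT2, Conjectures 1.6 and 1.4].

* **Vanishing conjecture.** $h^{2j,0}(X)\neq0$ for all $j\le k$. In particular, there is a zero if $h^{2,0}(X)=0$.
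* **Splitting conjecture.** $X$ has a Poisson covering by the product of a $2k$-dimensional holomorphic symplectic manifold and a Poisson manifold.

They proved the first for projective manifolds with $n\le6$, Fano manifolds with $n=7$, and Fano manifolds with $n=8$ and $b_2=1$. The second was known for projective manifolds with $n\le5$ or $k=1$, in corank at most one (see [DPPT2]), and when there is a compact leaf with finite fundamental group [DPPT1].

Both conjectures are tied to regular foliations $F$ with $c_1(F)=0$. These have been described in codimension one [To], when $F$ is numerically flat [PT, DPPT2], and on projective manifolds when $F$ has rank two [DPPT2] or has a compact leaf [LPT]. It was also known that $F$ is a direct summand of $T_X$ when $K_X$ is pseudoeffective, or when $X$ is projective and $F$ has codimension two [LPT, DPPT2].

### New results

We prove both conjectures in full.

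**Theorem A.** Let $\sigma$ be a Poisson structure on $X$ with minimal rank $2k$.

1. The closure of every symplectic leaf, in the usual topology, contains a point of rank $2k$.
2. There is a holomorphic 2-form of constant rank $2k$. Hence $h^{2j,0}(X)\ne0$ for $j\le k$.
3. $\sigma$ has a zero if and only if $\langle\zeta,\sigma\rangle=0$ for all $\zeta\in H^0(X,\Omega_X^2)$.

Part 3 is the Poisson analogue of the classical criterion for zeros of vector fields [CL]. It shows that all the loci in Bondal's conjecture are nonempty, in every dimension. We do not prove the dimension bounds in that conjecture.

**Theorem B.** With the same notation, the universal cover of $X$ is a product of Poisson manifolds
$$Y\times\mathbb C^{2m}\times N,\qquad \dim Y+2m=2k.$$
Here $Y$ is a simply connected compact Kähler holomorphic symplectic manifold, $\mathbb C^{2m}$ has a constant symplectic structure, and the Poisson structure of $N$ has a zero. The factor $Y$ already splits off on a finite étale cover. If $X$ is simply connected, then $X=Y\times N$.

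**Theorem C.** Let $F\subset T_X$ be an integrable subbundle with $c_1(F)=0$.

1. $F$ has a complement in $T_X$, every complement is integrable, and $\det F$ is torsion.
2. There is a finite étale cover $Y\times Z\to X$ on which $F=T_Y\oplus F_0$. Here $Y$ is simply connected with trivial canonical bundle, and $F_0\subset T_Z$ is an integrable, unitary flat subbundle.
3. For every complement $G$, the universal cover is a product $Y\times\mathbb C^m\times N$ in which $F=T_{Y\times\mathbb C^m}$ and $G=T_N$.

The case $F=T_X$ is the Beauville–Bogomolov theorem [Be], which we use. For bihermitian geometry we obtain the following.

**Corollary D.** Let $(M,g,J_+,J_-)$ be a compact connected bihermitian manifold. Suppose $X=(M,J_+)$ admits a Kähler metric and $h^{2,0}(X)=0$. Then $M_0=\{[J_+,J_-]=0\}$ is nonempty. If also $H^0(X,\operatorname{End}T_X)=\mathbb C$, as for $\mathbb{CP}^n$, then up to the sign of $J_-$ the operator $J_++J_-$ is everywhere invertible and $M_0=\{J_+=J_-\}$.

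Gindi obtained the last equality for threefolds under the hypothesis $\dim M_0\le1$.

### Method and credit

The new analytic input is Proposition 2.1. Combining a Monge–Ampère equation with volume comparison is an idea from the study of fundamental groups of manifolds with nef anticanonical class [DPS, Pa]. Their arguments use a compact quotient, which a leaf does not have. We replace it with a weight built from the Monge–Ampère potential.

Passing from almost invariant densities to an invariant measure follows Plante and Sullivan (see [Su]). The Hodge-theoretic passage from such a measure to a splitting is in [LPT, DPPT2], and the endomorphism used in Section 3 appears in [DPPT1]. Section 5 follows the strategy of [Dr, HP] for the singular Beauville–Bogomolov theorem, with a prolongation argument in place of Berger's classification.

Theorem A and Corollary D use only classical results. Theorems B and C also use Ou's algebraicity criterion, stated in Section 4. Beauville's conjecture on split tangent bundles is proved in the recent preprint [OA]. Combined with Proposition 3.1, it gives a second route to the splitting conjecture. We do not use it.

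### Conventions

A line bundle on $X$ with $c_1=0$ is unitary flat. For a unitary flat bundle $P$ we identify $\bar P=P^*$. Hodge theory gives:

* **(H1)** Holomorphic $P$-valued forms are closed.
* **(H2)** Every $\bar\partial$-closed $P^*$-valued $(0,e)$-form equals $\bar\zeta+\bar\partial\gamma$, with $\zeta\in H^0(X,\Omega^e_X\otimes P)$ and $\gamma$ smooth.

We extend the map $a\mapsto\iota_a\omega$ on $(1,0)$-vectors multiplicatively to a map $w\mapsto w^\flat$ from $e$-vectors to $(0,e)$-forms. If $w$ is holomorphic, possibly with flat coefficients, then $\bar\partial w^\flat=0$.

## 2. Invariant measures

A complete Kähler manifold has *bounded geometry* if every point is the centre of a holomorphic coordinate ball of fixed radius, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives of each order. Let $C_b^\infty$ denote the bounded functions with uniformly bounded derivatives of each order in these charts.

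We use the following theorem of Cheng and Yau [CY, Theorem 4.4]. If $(M,\omega)$ has bounded geometry and dimension $p$, and if $f\in C_b^\infty$ and $\varepsilon>0$, then
$$(\omega+i\partial\bar\partial u)^p=e^{\varepsilon u+f}\omega^p \tag{1}$$
has a smooth solution $u$, bounded together with its first two derivatives, such that $\omega+i\partial\bar\partial u$ is uniformly equivalent to $\omega$. The bounds depend on $\varepsilon$.

**Proposition 2.1.** Let $(M,\omega)$ be a connected complete Kähler manifold of dimension $p\geq1$ with bounded geometry. Suppose that
$$\operatorname{Ric}(\omega)-i\partial\bar\partial f\ge-\varepsilon\omega$$
for some $f\in C_b^\infty$ and $\varepsilon>0$. Then there is a positive Lipschitz function $h\in L^2(M)$ with
$$\int_M|dh|^2\,\omega^p\le p^2\varepsilon\int_M h^2\,\omega^p .$$

*Proof.* Solve (1) and put $\omega'=\omega+i\partial\bar\partial u$. This metric is complete, and
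$$\operatorname{Ric}(\omega')=\operatorname{Ric}(\omega)-i\partial\bar\partial f-\varepsilon(\omega'-\omega)\ge-\varepsilon\omega'.$$
Let $r$ be the $\omega'$-distance from a fixed point. By Bishop's comparison theorem, $\{r\le R\}$ has volume at most $C\exp(\sqrt{(2p-1)\varepsilon}\,R)$. Hence
$$\varphi=\exp(-\sqrt{p\varepsilon}\;r)$$
lies in $W^{1,2}$, for either of the two equivalent metrics.

From now on norms, gradients and $\Delta=\operatorname{div}\nabla$ refer to $\omega$. Put $\tau=\operatorname{tr}_\omega\omega'=p+\frac12\Delta u$. Since $\omega'\le\tau\omega$, we have almost everywhere
$$|d\varphi|^2\le p\varepsilon\,\tau\varphi^2.$$
We have no bound on $\tau$ that is uniform in $\varepsilon$, but a weight cancels it. Set
$$\psi=\tfrac12p\varepsilon u,\qquad h=\varphi e^{\psi}.$$
Then $\Delta\psi=p\varepsilon(\tau-p)$, and expanding gives
$$
\begin{aligned}
|dh|^2-\operatorname{div}(h^2\nabla\psi)
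&=e^{2\psi}|d\varphi|^2-h^2|d\psi|^2-h^2\Delta\psi\\
&\le h^2\big(p\varepsilon\tau-p\varepsilon(\tau-p)\big)=p^2\varepsilon h^2 .
\end{aligned}
$$
The functions $\psi$, $|d\psi|$ and $\Delta\psi$ are bounded. So the locally Lipschitz vector field $h^2\nabla\psi$ and its divergence are both integrable. As $M$ is complete, the divergence has integral zero. ∎

A *lamination of dimension $p\ge 1$* in $X$ is a nonempty compact set $K$ with a continuous rank $p$ subbundle $E\subset T_X|_K$, satisfying the following condition. Each point of $K$ has a holomorphic polydisc chart $\mathbb D^p\times\mathbb D^{n-p}$ in which $K=\mathbb D^p\times K_0$ and $E$ is tangent to the plaques $\mathbb D^p\times\{y\}$. The plaques glue to leaves.

A *defining $p$-vector* is a section $v\in H^0(X,\Lambda^pT_X\otimes P^*)$, with $P$ a unitary flat line bundle, which spans $\Lambda^pE\otimes P^*$ at each point of $K$.

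**Theorem 2.2.** If a lamination $(K,E)$ has a defining $p$-vector, there is a probability measure $\mu$ on $K$ such that the current
$$T(\alpha)=\int_K\frac{\alpha|_E}{\omega^p|_E}\,d\mu\qquad(\alpha\text{ a smooth $2p$-form on }X)$$
is closed. The support of $\mu$ is a union of leaves.

*Proof.* Let $M$ be a leaf. Finitely many relatively compact charts cover $K$, so $(M,\omega|_M)$ is complete with bounded geometry. The function $f=-\log|v|^2$ is smooth near $K$, so $f|_M\in C_b^\infty$. Since $P$ is flat, $\operatorname{Ric}(\omega|_M)=i\partial\bar\partial f|_M$.

Proposition 2.1 therefore applies for every $\varepsilon>0$. Normalize the resulting functions by $\int_Mh_\varepsilon^2\omega^p=1$. Let $\mu$ be a weak limit, along a sequence $\varepsilon\to0$, of the measures $h_\varepsilon^2\omega^p$ pushed forward to $K$. For a smooth $(2p-1)$-form $\gamma$ on $X$, Stokes' theorem on the complete manifold $M$ gives
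$$\Big|\int_Mh_\varepsilon^2\,d\gamma\Big|=\Big|\int_M2h_\varepsilon\,dh_\varepsilon\wedge\gamma\Big|\le C_p\sqrt\varepsilon\,\sup|\gamma| .$$
Hence $T(d\gamma)=0$.

In a chart, let $dV$ be the Euclidean volume form of $\mathbb D^p$. Take $\gamma=\chi\,\iota_a dV$, with $\chi$ a test function and $a$ a constant real vector field along $\mathbb D^p$. The identity $T(d\gamma)=0$ says that the measure $(dV/\omega^p|_E)\mu$ is locally invariant under translations along the plaques. So its support is a union of plaques. ∎

**Corollary 2.3.** Let $v$ be a defining $p$-vector of a lamination. Suppose $v^\flat=\bar\Theta+\bar\partial\gamma$ on $X$, with $\Theta\in H^0(X,\Omega_X^p\otimes P)$. Then $\langle\Theta,v\rangle$ is a nonzero constant.

*Proof.* Choose a smooth $P$-valued $(p,0)$-form $\theta$ on $X$ with $\langle\theta,v\rangle=1$ near $K$. Its restriction to a leaf is holomorphic of top degree, hence closed. On each leaf we also have $\theta\wedge\partial\gamma=0$ by type, so
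$$\theta\wedge\bar\partial\gamma=\pm\, d(\theta\wedge\gamma)$$
there. Computing in a unitary frame of the leaf gives $\theta\wedge v^\flat=c\,\omega^p$, where $c\neq0$ depends only on $p$. Therefore
$$T(\theta\wedge\bar\Theta)=T(\theta\wedge v^\flat)=c\ne0 .$$
So $\Theta|_E$ is not identically zero. The function $\langle\Theta,v\rangle$ is thus not identically zero, and it is constant because it is holomorphic on $X$. ∎

## 3. Zeros of Poisson structures

**Proposition 3.1.** Let $\sigma$ be a Poisson structure on $X$. Let $C$ be a nonempty compact union of symplectic leaves, and let $2k$ be the minimal rank of $\sigma$ on $C$. Then there are decompositions
$$T_X=E\oplus E',\qquad\sigma=\sigma_1+\sigma_2,$$
where $E$ and $E'$ are integrable, $\operatorname{rk}E=2k$, $\sigma_1\in H^0(\Lambda^2E)$ is nondegenerate, and $\sigma_2\in H^0(\Lambda^2E')$. In local product charts, $\sigma_1$ and $\sigma_2$ are pulled back from the two factors.

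*Proof.* We may assume $k\ge1$. The set $K\subset C$ of points of rank $2k$ is a compact union of leaves. By Weinstein's local splitting theorem [We], $(K,\operatorname{im}\sigma|_K)$ is a lamination. It has the defining $2k$-vector $\sigma^k$.

By (H2), write $\sigma^\flat=\bar\zeta+\bar\partial\gamma$ with $\zeta\in H^0(X,\Omega^2_X)$. Then $(\sigma^k)^\flat-\bar\zeta^k$ is $\bar\partial$-exact. Corollary 2.3 gives $\langle\zeta^k,\sigma^k\rangle\neq0$. So $\zeta$ is nondegenerate on $\operatorname{im}\sigma_x$ for $x\in K$.

View $\sigma$ and $\zeta$ as maps between $T_X$ and $\Omega^1_X$, and put $A=\sigma\zeta\in H^0(\operatorname{End}T_X)$. For $x\in K$, the map $A_x$ takes values in $\operatorname{im}\sigma_x$ and is invertible on it. It therefore has exactly $2k$ nonzero eigenvalues, counted with multiplicity. The characteristic polynomial of $A$ is constant on $X$. Hence
$$E=\operatorname{im}A^n,\qquad E'=\ker A^n$$
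are complementary subbundles, and $\operatorname{rk}E=2k$.

The identity $A\sigma=\sigma A^t$ shows that $\sigma$ maps $E^*$ into $E$ and $E'^*$ into $E'$. This gives $\sigma=\sigma_1+\sigma_2$. Since $E\subset\operatorname{im}\sigma$, the bivector $\sigma_1$ is nondegenerate.

Let $\eta$ be the holomorphic 2-form that has kernel $E'$ and equals $\sigma_1^{-1}$ on $E$. It is closed by (H1). So $E'$ is integrable, and if $x=(x_1,\dots,x_{2k})$ is a local submersion defining $E'$, then $\eta$ is pulled back by $x$. Thus the brackets $\{x_i,x_j\}$ are functions of $x$. The Hamiltonian vector fields of the $x_i$ span $E$, and their commutators are Hamiltonian fields of functions of $x$. Hence $E$ is integrable.

Let $y$ be a local submersion defining $E$. Then $\{x_i,y_a\}=0$, and the Jacobi identity gives $\{x_i,\{y_a,y_b\}\}=0$. So $\{y_a,y_b\}$ is a function of $y$. ∎

**Proof of Theorem A.** The closure $C$ of a leaf is invariant under local Hamiltonian flows, so it is a compact union of leaves. By Proposition 3.1, the rank of $\sigma$ is everywhere at least its minimum on $C$. This proves part 1. The form $\eta$ proves part 2.

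For part 3, each $\langle\zeta,\sigma\rangle$ is constant, so it vanishes if $\sigma$ has a zero. If $\sigma$ has no zero, then $\langle\eta,\sigma\rangle=\pm k\ne0$. ∎

## 4. Foliations with $c_1=0$ are polystable direct summands

Let $F\subset T_X$ be an integrable subbundle of rank $p\geq1$ with $c_1(F)=0$, and put $P=\det F$. Then $(X,F)$ is a lamination, and the tautological section $v\in H^0(\Lambda^pT_X\otimes P^*)$ is a defining $p$-vector. Fix $T$ and $\mu$ as in Theorem 2.2.

**Lemma 4.1.** Let $S\subset T_X$ be a saturated subsheaf of rank $e\ge1$ with $c_1(S)=0$. Put $Q=\det S$, and let $w\in H^0(\Lambda^eT_X\otimes Q^*)$ be the section given by the inclusion.

(a) If $\langle\zeta,w\rangle\neq0$ for some $\zeta\in H^0(\Omega_X^e\otimes Q)$, then $S$ is a direct summand of $T_X$.

(b) If $T_X=S\oplus S'$, then $S'$ is integrable.

*Proof.* (a) The pairing is constant, so $w$ vanishes nowhere. By continuity $w$ is decomposable everywhere, so it defines a subbundle. This subbundle equals $S$, because both are saturated and they agree generically. The map
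$$T_X\to\Lambda^{e-1}S^*\otimes Q,\qquad a\mapsto(\iota_a\zeta)|_S,$$
is an isomorphism on $S$. Its kernel is a complement.

(b) Extend the tautological section of $\Lambda^eS^*\otimes Q$ to a $Q$-valued holomorphic $e$-form with kernel $S'$. This form is closed by (H1), so its kernel is integrable. ∎

**Proof of Theorem C(1).** By (H2), Corollary 2.3 and Lemma 4.1, $F$ has a complement, and every complement is integrable. Corollary 2.3 also shows that $v^\flat$ is not $\bar\partial$-exact. By [DPPT2, §3.4], a foliation with $c_1=0$ and $[v^\flat]\neq0$ in $H^p(X,P^*)$ has torsion determinant. We do not use the torsion statement below. ∎

Fix a complement $G$. Let $\theta\in H^0(\Omega^p_X\otimes P)$ be the form with kernel $G$ and $\langle\theta,v\rangle=1$.

**Lemma 4.2.** Every saturated subsheaf $S\subset F$ with $c_1(S)=0$ is a direct summand of $T_X$.

*Proof.* Let $e,Q,w$ be as in Lemma 4.1, and put $\xi=\iota_w\theta$. This is a nonzero holomorphic $(p-e)$-form with values in $P\otimes Q^*$. It is closed by (H1), and contraction with $G$ kills it.

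Take a product chart $(x,y)$ for $F\oplus G$ and a flat frame of $P\otimes Q^*$. Then $\xi=\sum\xi_I(x)\,dx^I$, with coefficients independent of $y$. By the identity theorem, $\xi$ does not vanish identically on any plaque of $F$. On leaves, $\bar\xi\wedge\xi\wedge\omega^e$ is a fixed nonzero multiple of $|\xi|_F|^2\,\omega^p$. Since $\operatorname{supp}\mu$ contains a leaf,
$$T(\bar\xi\wedge\xi\wedge\omega^e)\neq0 .$$

On a leaf, every $(e,0)$-form $\beta$ satisfies
$$\xi\wedge\beta=\pm\langle\beta,w\rangle\,\theta. \tag{2}$$
Expanding $\omega^e$ and applying (2) gives $\theta\wedge w^\flat=c\,\xi\wedge\omega^e$ on leaves, where $c\ne0$ depends only on $p$ and $e$.

Write $w^\flat=\bar\zeta+\bar\partial\gamma$ as in (H2). The forms $\bar\xi$ and $\theta$ are closed, and $\theta\wedge\partial\gamma=0$ on leaves. So $\bar\xi\wedge\theta\wedge\bar\partial\gamma=\pm d(\bar\xi\wedge\theta\wedge\gamma)$ on leaves. Therefore
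$$T(\bar\xi\wedge\theta\wedge\bar\zeta)=T(\bar\xi\wedge\theta\wedge w^\flat)=c\,T(\bar\xi\wedge\xi\wedge\omega^e)\ne0 .$$
Thus $(\xi\wedge\zeta)|_F\not\equiv0$. By (2), $\langle\zeta,w\rangle\ne0$, and Lemma 4.1 applies. ∎

We now need the following result. For projective $X$ it goes back to Bost, Bogomolov–McQuillan, Campana–Păun and Druel.

**Ou's criterion** [Ou, Theorem 1.4]. Let $S\subset T_X$ be a saturated involutive subsheaf. Then $S$ is generically the kernel of the differential of a dominant meromorphic map from $X$ to a compact analytic variety, in each of these cases:

(i) $\mu_{\min}(S)>0$ with respect to some Kähler class;

(ii) $S$ is a subbundle, and $\mathcal O(1)$ is not pseudoeffective on the bundle of lines in $S$.

**Lemma 4.3.** $F$ is slope semistable with respect to every Kähler class.

*Proof.* Suppose not. Let $S\subset F$ be the maximal destabilizing subsheaf, of rank $e$ and slope $s>0$. If $e\geq 2$, then $\Lambda^2S$ modulo torsion is semistable of slope $2s>\mu_{\max}(F/S)$. So the bracket map $\Lambda^2S\to F/S$ vanishes, and $S$ is involutive.

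By (i), there are a Kähler modification $\pi:X'\to X$ and a surjective holomorphic map $f:X'\to B$ inducing $S$. Over a dense Zariski open set $B^\circ\subset B_{\rm reg}$, the map $f$ is a proper submersion. By Berndtsson's theorem [Bn, Theorem 1.2],
$$V=f_*(K_{X'/B}\otimes\pi^*P)|_{B^\circ}$$
is a vector bundle whose $L^2$ metric is semipositively curved. Since $S\subset F$, the form $\pi^*\theta$ has nonzero image in $f^*\Omega_B^{p-e}\otimes K_{X'/B}\otimes\pi^*P$. The first factor is trivial along fibres, so $V\ne0$.

Let $U\subset X$ be a dense Zariski open set which $\pi$ identifies with an open subset of $f^{-1}(B^\circ)$. In a local frame of $\det S^*\otimes P$, define for $x\in U$
$$\phi(x)=\sup\{\log|a(x)|^2:\ a\in V_{f(x)},\ \|a\|_{L^2}\le1\}.$$
This is the logarithm of the squared norm of the evaluation section of the seminegatively curved bundle $f^*V^*$. So $\phi$ is plurisubharmonic, and it is not identically $-\infty$.

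Near any point of $X$ where $S$ is a subbundle, take a foliation chart for $S$. For $x\in U$, the plaque through $x$, minus a proper analytic subset, embeds in the fibre $f^{-1}(f(x))$. Each $a\in V_{f(x)}$ is $L^2$ and holomorphic there, so it extends over the plaque. The mean value inequality now bounds $\phi$ from above on a smaller chart.

Hence $\phi$ extends plurisubharmonically over the locus where $S$ is a subbundle. It then extends over the remaining set, which has codimension at least two. So $\det S^*\otimes P$ is pseudoeffective. This gives $\deg S\le0$, a contradiction. ∎

**Proposition 4.4.** We have $F=E_1\oplus\dots\oplus E_l$, where each $E_i$ is $\omega$-stable, integrable, and has $c_1(E_i)=0$. The complements $E_i'=G\oplus\bigoplus_{j\ne i}E_j$ are integrable.

*Proof.* The case $n=1$ is trivial. Let $S\subset F$ be saturated of $\omega$-degree zero. By Lemma 4.3, the function $\alpha\mapsto c_1(S)\cdot\alpha^{n-1}$ on the Kähler cone attains its maximum at $[\omega]$. Differentiating gives $c_1(S)\cdot[\omega]^{n-2}\cdot\beta=0$ for all $\beta\in H^{1,1}(X,\mathbb R)$. By hard Lefschetz, $c_1(S)=0$. By Lemma 4.2, $S$ is a direct summand.

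So $F$ is a direct sum of stable bundles with $c_1=0$. Each $E_i'$ is integrable by Lemma 4.1(b). Hence so is $E_i=F\cap\bigcap_{j\ne i}E_j'$. ∎

## 5. The non-flat summands

**Proposition 5.1.** Let $T_X=E\oplus E'$, with both summands integrable and $c_1(E)=0$. Suppose $E$ is not unitary flat, and is stable on every connected finite étale cover with respect to the pullback of $\omega$. Then some finite étale cover is a product $Y\times Z$ with $E=T_Y$ and $E'=T_Z$, where $Y$ is simply connected with trivial canonical bundle.

*Proof.* By the Uhlenbeck–Yau theorem [UY], $E$ has a Hermite–Einstein metric. Let $\nabla$ be its Chern connection and $R$ its curvature. Since $c_1(E)=0$, we have $R\wedge\omega^{n-1}=0$ and $\operatorname{tr}R=0$. By hypothesis $R\not\equiv0$. Let $r=\operatorname{rk}E$, and let $V$ be a fibre of $E$.

**Step 1. The restricted holonomy group is transitive on $\mathbb P(V)$.**

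Let $H\subset U(V)$ be the closure of the holonomy group. After a finite étale cover, $H$ is connected. It acts irreducibly on $V$ by stability, so its centre consists of scalars. The holonomy algebra is a nonzero ideal of $\operatorname{Lie}H$ consisting of traceless elements. Its complexification $\mathfrak h$ is therefore semisimple, and $V$ is a direct sum of copies of one faithful irreducible $\mathfrak h$-module.

Consider the map
$$\delta:V^*\otimes\mathfrak h\to\Lambda^2V^*\otimes V,\qquad\delta(b)(a_1,a_2)=b(a_1)a_2-b(a_2)a_1 .$$
Its kernel is the first prolongation $\mathfrak h^{(1)}$. We claim that $\mathfrak h^{(1)}\neq0$.

Suppose $\delta$ is injective. Let $\mathfrak h_E\subset\operatorname{End}E$ be the parallel subbundle defined by $\mathfrak h$. Orthogonal projection onto the image of $\delta$ gives a parallel, hence holomorphic, left inverse
$$\lambda:\Lambda^2E^*\otimes E\to E^*\otimes\mathfrak h_E .$$
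Since $E$ is integrable, the restriction $\nabla|_E$ of $\nabla$ to directions in $E$ has a torsion tensor $t\in C^\infty(\Lambda^2E^*\otimes E)$.

In a holomorphic frame, let $b\in C^\infty(E^*\otimes\operatorname{End}E)$ be the connection matrix of $\nabla|_E$. Then $\bar\partial b$ is a component of $R$, so it takes values in $E^*\otimes\mathfrak h_E$. Brackets of holomorphic vector fields are holomorphic, so $\bar\partial t=\delta(\bar\partial b)$. Consequently $\bar\partial(b-\lambda t)=0$. Thus $\nabla|_E-\lambda t$ is a holomorphic partial connection on $E$ along $E$.

The formula $D_{a'}a=\operatorname{pr}_E[a',a]$ gives a holomorphic partial connection on $E$ along $E'$. Together these form a holomorphic connection on $E$. By Atiyah's theorem, all Chern classes of $E$ vanish. A Hermite–Einstein bundle with $c_1=c_2=0$ is flat [Ko, Ch. IV]. This contradiction proves the claim.

Next, $V$ consists of a single copy. Otherwise, take $b\in\mathfrak h^{(1)}$ and $a_1,a_2$ in different copies. The vector $b(a_1)a_2=b(a_2)a_1$ lies in both copies, so it is zero. Faithfulness then gives $b=0$, contrary to the claim.

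We now use the classification of Cartan and Kobayashi–Nagano ([KN]; see also the tables in [Le, §4.3]). An irreducible complex subalgebra of $\mathfrak{gl}(V)$ with nonzero first prolongation is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, or else contains the scalars. Since $\mathfrak h$ is semisimple, the restricted holonomy group is $SU(r)$ or $Sp(r/2)$, with $r\ge2$. Both are transitive on $\mathbb P(V)$.

**Step 2. $\mathcal O(1)$ is not pseudoeffective on the bundle $\pi:\mathbf P\to X$ of lines in $E$.**

The connection splits $T\mathbf P$ into vertical and horizontal parts. The Chern form of $\mathcal O(1)$ splits accordingly as $\rho=\rho_V+\rho_H$. Here $\rho_V$ is the Fubini–Study form of the fibres. At the point $[a]$, the form $\rho_H$ is a fixed multiple of $\pi^*\langle Ra,a\rangle/|a|^2$, so $\rho_H\wedge\pi^*\omega^{n-1}=0$. The closed form
$$\Psi=\rho^{r-1}\wedge\pi^*\omega^{n-1}=\rho_V^{r-1}\wedge\pi^*\omega^{n-1}$$
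therefore satisfies $\rho\wedge\Psi=0$.

Suppose $\Sigma$ is a closed positive current in the class $[\rho]$. Then $\int\Sigma\wedge\Psi=0$. In a unitary frame adapted to the splitting, $\Sigma$ is a positive semidefinite matrix of measures, and $\Sigma\wedge\Psi$ is a positive multiple of the trace of its horizontal block. So that block vanishes. By Cauchy–Schwarz the mixed blocks vanish too.

Let $\mathcal N$ be the $C^\infty$-module of real vector fields $W$ on $\mathbf P$ with $\iota_W\Sigma=0$. We have shown that it contains the horizontal fields. Since $d\Sigma=0$, the flow of any $W\in\mathcal N$ preserves $\Sigma$. So $\mathcal N$ is closed under brackets and invariant under these flows.

The vertical part of the bracket of two horizontal lifts is the curvature, acting on the fibres. Compositions of flows of horizontal lifts realize parallel transport along all broken geodesics, and these approximate all paths. By the Ambrose–Singer theorem, the values of $\mathcal N$ at a point therefore contain the tangent space to its restricted holonomy orbit. By Step 1, this is the whole vertical space.

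Hence $\mathcal N$ contains all vector fields, and $\Sigma=0$. This is impossible, because $[\rho]$ is nonzero on a fibre.

**Step 3. All leaves of $E$ are compact with finite holonomy.**

By Ou's criterion (ii), $E$ is induced by a meromorphic map $f$. Let $U$ be a dense Zariski open set on which $f$ is a holomorphic submersion, and let $x\in U$. The closure of the component through $x$ of the fibre of $f|_U$ is a compact irreducible $r$-dimensional subvariety tangent to $E$. In a foliation chart each of its local branches is a plaque. So it is a compact leaf.

Every leaf meeting $U$ meets it in a connected set, on which $f$ is constant. Moreover, $f$ is injective on a small transversal at $x$. So the leaf through $x$ has trivial holonomy.

Pereira's global stability theorem [Pe] states that if a regular holomorphic foliation on a compact Kähler manifold has one compact leaf with finite holonomy, then all its leaves are compact with finite holonomy. This completes Step 3.

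**Step 4. The product decomposition.**

By Reeb stability, each leaf has a saturated neighbourhood with a finite Galois cover on which the leaves are the fibres of a proper holomorphic submersion onto a small ball $B$. The foliation $E'$ is a flat holomorphic Ehresmann connection for this submersion. So the cover is $L\times B$, with $E=T_L$, $E'=T_B$ and $c_1(L)=0$.

The class $[\omega|_{L\times\{b\}}]\in H^2(L,\mathbb R)$ does not depend on $b$. Let $\omega_1$ be the unique Ricci-flat Kähler form on $L$ in this class, given by Yau's theorem. Fibre integration gives a Kähler form on $B$,
$$\omega_2=\Big(\int_L\omega^r\Big)^{-1}\int_L\omega^{r+1}.$$
Both forms are invariant under the Galois group. Near a leaf with trivial holonomy they depend only on $E$, $E'$ and $\omega$, and such leaves are dense. So the forms $\omega_1+\omega_2$ glue to a Kähler metric on $X$ for which $E$ and $E'$ are parallel.

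By de Rham's theorem, the universal cover of $X$ is a Kähler product $\tilde L\times\tilde B$, on which $\pi_1(X)$ acts diagonally. The factor $\tilde L$ covers a compact Ricci-flat leaf. By [Be], $\tilde L=\mathbb C^m\times Y$, with $Y$ compact and simply connected with trivial canonical bundle.

Holomorphic isometries preserve this last decomposition. So $E$ has a unitary flat direct summand of rank $m$. As $E$ is stable and not unitary flat, $m=0$.

The group of holomorphic isometries of $Y$ is compact. It is finite, because $H^0(Y,T_Y)=0$ by the Bochner principle. So a finite index subgroup $\Gamma\subset\pi_1(X)$ acts trivially on $Y$. The corresponding cover of $X$ is $Y\times(\tilde B/\Gamma)$. ∎

## 6. Proofs of Theorems C and B

Let $Y$ be a simply connected compact Kähler manifold with trivial canonical bundle, and let $Z$ be compact. Then $H^0(T_Y)=H^0(\Omega^1_Y)=0$, so the Künneth formula gives
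$$H^0(\operatorname{End}T_{Y\times Z})=H^0(\operatorname{End}T_Y)\oplus H^0(\operatorname{End}T_Z). \tag{3}$$

**Proof of Theorem C(2).** We argue by induction on $\operatorname{rk}F$. Proposition 4.4 applies on every connected finite étale cover. Choose a cover and a decomposition $F=\bigoplus E_i$ with the largest possible number of stable summands. The pullback of a Hermite–Einstein bundle is polystable, so by maximality each $E_i$ remains stable on all further covers.

If every $E_i$ is unitary flat, take $Y$ to be a point. Otherwise, suppose $E_1$ is not. By Proposition 5.1, a further cover is $Y_1\times Z_1$, with $E_1=T_{Y_1}$ and $E_1'=T_{Z_1}$. Applying (3) to the projection onto $\bigoplus_{i>1}E_i$ shows that this bundle is pulled back from a subbundle $F_1\subset T_{Z_1}$. The bundle $F_1$ is integrable and has $c_1=0$. The induction hypothesis for $(Z_1,F_1)$ finishes the proof. ∎

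**Proof of Theorem C(3).** Work on the cover $Y\times Z$. By (3), the projection onto $G$ along $F$ is pulled back from $Z$. So $G$ is the pullback of a complement $G_0$ of $F_0$.

The projection $T_Z\to F_0$ along $G_0$ is a holomorphic 1-form with values in the unitary flat bundle $F_0$. It is closed by (H1). On the universal cover $\tilde Z$, choose a parallel frame $a_1,\dots,a_m$ of $F_0$. The projection then equals $\sum dx_i\otimes a_i$ for holomorphic functions $x_i$ with $a_i(x_j)=\delta_{ij}$.

The fields $a_i$ are bounded with respect to a metric pulled back from $Z$, so they are complete. They commute, because $[a_i,a_j]$ lies in $F_0$ and kills every $x_l$. They therefore define an action of $\mathbb C^m$ for which $x:\tilde Z\to\mathbb C^m$ is equivariant. It follows that $\tilde Z=\mathbb C^m\times N$ with $N=x^{-1}(0)$, and that $F_0=T_{\mathbb C^m}$ and $G_0=T_N$. ∎

**Proof of Theorem B.** Apply Proposition 3.1 with $C=X$. The section $\sigma_1^k$ trivializes $\det E$, so Theorem C applies with $F=E$ and $G=E'$.

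On the finite cover $Y\times Z$, the bivector $\sigma_1$ is a section of $\Lambda^2(T_Y\oplus F_0)$. Since $H^0(T_Y)=0$, the Künneth formula gives $\sigma_1=\sigma_Y+\sigma_0$, with $\sigma_Y\in H^0(Y,\Lambda^2T_Y)$ and $\sigma_0\in H^0(Z,\Lambda^2F_0)$. Both are nondegenerate. The bivector $\sigma_2$ is also pulled back from $Z$. So $Y\times Z$ is a Poisson product with $Y$ symplectic.

By (H1), $\sigma_0$ is parallel. It is therefore a constant symplectic bivector on the Euclidean factor, which must have even dimension. By Proposition 3.1, $\sigma_2$ is pulled back from $N$. It vanishes wherever $\sigma$ has rank $2k$.

If $X$ is simply connected, its universal cover is compact, so the Euclidean factor is a point. ∎

## 7. Proof of Corollary D

Hitchin's Poisson structure vanishes exactly on $M_0$. So $M_0\neq\emptyset$ by Theorem A.

Now assume $H^0(\operatorname{End}T_X)=\mathbb C$. We use the holomorphic structure on $TM\otimes\mathbb C$ defined by the Bismut connection $\nabla^-$ [Gi, §3.1 and §8.1]. For this structure, $T_-^{1,0}$ and $T_-^{0,1}$ are holomorphic subbundles. There is also a holomorphic exact sequence
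$$0\to T_+^{0,1}\cong\Omega_X^1\to TM\otimes\mathbb C\xrightarrow{\ q\ }T_X\to0,$$
whose extension class is represented by a constant multiple of $\partial\omega_+$. Here $\omega_+=g(J_+\cdot,\cdot)$.

The form $\partial\omega_+$ is $d$-closed and $\partial$-exact. By the $\partial\bar\partial$-lemma it is $\bar\partial$-exact. So $q$ has a holomorphic right inverse $s$.

Let $\Pi$ be the projection onto $T_-^{1,0}$ along $T_-^{0,1}$. The endomorphisms $q\Pi s$ and $q(1-\Pi)s$ of $T_X$ are scalars with sum $1$. After changing the sign of $J_-$ if necessary, $q\Pi s\ne0$. Then
$$q|_{T_-^{1,0}}=-\tfrac i2(J_++J_-)|_{T_-^{1,0}}$$
is an isomorphism onto $T_X$ at every point. The kernel of the real operator $J_++J_-$ is $J_-$-invariant, so it is zero. Finally, the identity $[J_+,J_-]=(J_+-J_-)(J_++J_-)$ gives $M_0=\{J_+=J_-\}$. ∎
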